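\documentclass[10pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cH}{\mathcal H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Finite time blow-up]{Finite time blow-up for a strongly dispersive Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textit{Abstract}. We prove that the one-dimensional KdV-KdV system, the most dispersive of the (abcd) Boussinesq systems for water waves, is not globally well-posed. There are real-valued, smooth, compactly supported data whose solutions blow up in finite time, in $L^2$ and in $L^\infty$. This answers a question of Saut and Xu. We first construct infinitely many smooth self-similar profiles of finite energy for the scale invariant part of the system. We then show that each profile describes the blow-up of the full system for a manifold of data of finite codimension. The profiles are obtained by a degree argument for a slowly modulated H\'enon-Heiles system.

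\tableofcontents

\section{Introduction}
\subsection{The general setting}

In one space dimension, the (abcd) systems of \cite{BCS1,BCL} for the elevation $\zeta$ and the velocity $v$ of long surface waves are
\begin{equation}\label{abcd}
\left\{\begin{aligned}
&\p_t\zeta+\p_xv+\epsilon\p_x(\zeta v)+\epsilon(a\p_x^3v-b\p_x^2\p_t\zeta)=0,\\
&\p_tv+\p_x\zeta+\tfrac\epsilon2\p_x(v^2)+\epsilon(c\p_x^3\zeta-d\p_x^2\p_tv)=0.
\end{aligned}\right.
\end{equation}
We study the KdV-KdV case $b=d=0$, $a=c>0$, on the line. For any $\epsilon>0$, the substitution $(\zeta,v)=\epsilon^{-1}U(t/\sqrt{a\epsilon},x/\sqrt{a\epsilon})$ turns it into
\begin{equation}\label{Bsq}
\p_tU+J(\p_x^3+\p_x)U+\p_xN(U)=0,\qquad
J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
N(U)=\begin{pmatrix}U_1U_2\\ \frac12U_2^2\end{pmatrix}.
\end{equation}

The methods developed for the KdV equation \cite{KPV1,KPV2} give local well-posedness of \eqref{Bsq} in $H^s(\R)$ for $s>3/4$ \cite{BCS2}, and the range has been extended to $s>-3/4$ \cite{BGK}. For data of order one in \eqref{abcd}, Saut and Xu \cite{SX1,SX2} obtained a lifespan of order at least $\epsilon^{-2/3}$, in one and two dimensions. In \cite[Section 6]{SX1} they ask whether the system is globally well-posed or has solutions that blow up. The conserved quantities
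\[
\int U_1U_2\,dx,\qquad \int\bigl(|\p_xU|^2-|U|^2-U_1U_2^2\bigr)dx
\]
have no sign and do not decide the question.

For other values of the parameters, global existence is known for the classical Boussinesq system \cite{A,Sc} and for small data in some Hamiltonian cases \cite{BCS2}. On the side of singularities, Bona and Chen \cite{BC} gave numerical evidence of blow-up for the BBM-BBM system. Bae and Granero-Belinch\'on \cite{BG} proved a conditional result for $b=d=0$, $a,c\le0$, with sign hypotheses on the solution during its whole lifespan. The recent overview in \cite[Section 1.2]{MM} records no blow-up theorem with hypotheses on the data alone. For scalar equations of KdV type, blow-up has been proved for complex-valued solutions \cite{Bi}, and for real solutions when the nonlinearity is $L^2$-critical \cite{MaMe} or slightly supercritical \cite{Ko,La}. The nonlinearity of \eqref{Bsq} is that of the KdV equation itself, so it is $L^2$-subcritical. We show that real solutions blow up nevertheless.

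The rest of the Introduction contains some heuristics and the statements. Section 2 collects preliminary material. Section 3 studies an autonomous Hamiltonian system that underlies the profiles. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 4 and 5.

\subsection{Heuristic analysis of the system \eqref{Bsq}}
At small scales the term $J\p_xU$ is of lower order. Without it, the system has the solution $\lambda^{-2}Q(x/\lambda)$, with $\lambda=(3(T-t))^{1/3}$, as soon as
\begin{equation}\label{profile}
2Q+yQ'+JQ'''+N(Q)'=0,\qquad y\in\R .
\end{equation}
The $L^2$ norm of this solution is $\lambda^{-3/2}\|Q\|_{L^2}$. For the KdV equation such growth is forbidden. Here the two families of waves $U_1\pm U_2$ contribute with opposite signs to $\int U_1U_2$, so they may grow together.

Equation \eqref{profile} contains no small parameter. We create one by looking for profiles that are tall, wide and rapidly oscillating. Locally they solve the traveling wave equations, which form a H\'enon-Heiles system with two slowly varying coefficients. Far from the origin, the profile follows an equilibrium of that system. Moving inwards, it leaves the equilibrium along the unstable manifold, and then oscillates until it reaches $y=0$. Similar transitions from a constant state to a wave train appear, for other equations, as the Whitham shocks of \cite{SH}.

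\subsection{The main results}

\begin{theorem}\label{thm1}
Equation \eqref{profile} has infinitely many nonzero solutions $Q\in C^\infty(\R;\R^2)$ with $Q_1$ even, $Q_2$ odd, and
\begin{equation}\label{decay}
|Q^{(j)}(y)|\le C_j\langle y\rangle^{-2-j}\quad\text{for all }j\ge0.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Let $Q\ne0$ satisfy \eqref{profile} and \eqref{decay}, let $k\ge2$ be an integer, and let $0<\beta<3/2$. For every sufficiently small $T>0$ there is a nonempty Lipschitz submanifold $\mathcal M_T$ of finite codimension in $H^k(\R;\R^2)$ with the following properties.
\begin{enumerate}
\item The solution $U$ of \eqref{Bsq} with datum in $\mathcal M_T$ belongs to $C([0,T);H^k)$ and satisfies
\begin{equation}\label{asym}
\bigl\|\lambda^2U(t,\lambda\,\cdot)-Q\bigr\|_{H^k}\le C\lambda^\beta,\qquad\lambda=(3(T-t))^{1/3}.
\end{equation}
In particular $\|U(t)\|_{L^2}\sim(T-t)^{-1/2}$ and $\|U(t)\|_{L^\infty}\sim(T-t)^{-2/3}$.
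\item The data in $C_c^\infty(\R;\R^2)$ are dense in $\mathcal M_T$. Their solutions are smooth on $[0,T)\times\R$.
\end{enumerate}
\end{theorem}

\begin{remark}
By scaling, \eqref{abcd} with $b=d=0$, $a=c>0$ has blow-up solutions with $C_c^\infty$ data for every $\epsilon>0$. These data are large, so there is no conflict with the lifespan estimates of \cite{SX1}.
\end{remark}

\subsection{Comments on the proofs of Theorems \ref{thm1} and \ref{thm2}}
The main work is in Theorem \ref{thm1}. We do not construct the modulated wave train. Instead we find an explicit hyperbola which trajectories cannot touch from above without crossing it. The region above it plays the role of an isolating block in the sense of Wa\.zewski and Conley \cite{CE}. A degree argument in two parameters produces trajectories that stay in this region down to $y=0$. Their phase at $y=0$ turns infinitely many times as the size of the profile increases, and this gives the last symmetry condition. The argument uses some explicit numerical inequalities, all of which can be checked with a pocket calculator.

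Theorem \ref{thm2} uses the known principle that a self-similar solution is stable up to finite codimension when its linearized flow is a compact perturbation of a contraction, see for instance \cite{MRRS,Li}. Here the compactness comes from local smoothing. The term $J\p_xU$ loses a derivative, and we remove it by a unitary conjugation.

\section{Preliminary}
\subsection{Definitions and notations}
We write $f\lesssim g$ for $f\le Cg$, $f\sim g$ for $f\lesssim g\lesssim f$, and $\langle y\rangle=(1+y^2)^{1/2}$. A smooth function $g$ on a half-line $[Y_0,\infty)$ belongs to $S^l$ if $|g^{(j)}(Y)|\le C_j\langle Y\rangle^{l-j}$ for all $j$. The letters $a,b,c,d$ no longer denote the parameters of \eqref{abcd}.

\subsection{The profile equation as a slow-fast system}
For $\delta>0$ consider
\begin{equation}\label{slow}
\delta^2h''=B-W^2,\qquad\delta^2W''=-M-hW,\qquad M'=h,\qquad B'=4Y-2W,
\end{equation}
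where the prime is $d/dY$. Differentiating the first two equations shows that
\begin{equation}\label{Qdef}
Q(y)=\bigl(Lh(Y),\ \sqrt2L(W(Y)-Y)\bigr),\qquad y=\sqrt2LY,\quad L=(2\delta^2)^{-1/3},
\end{equation}
solves \eqref{profile}. System \eqref{slow} is invariant under $(Y,h,W,M,B)\mapsto(-Y,h,-W,-M,B)$. It is therefore enough to find solutions on $[0,\infty)$ such that
\begin{equation}\label{goal}
h,\ W-Y\in S^{-2},\qquad W=h'=M=0\ \text{ at }Y=0.
\end{equation}

Let $\tau=(Y_0-Y)/\delta$, which increases towards the origin, and denote $d/d\tau$ by a dot. Then
\begin{equation}\label{fast}
\ddot h=B-W^2,\quad\ddot W=-M-hW,\quad\dot M=-\delta h,\quad\dot B=\delta(2W-4Y),\quad\dot Y=-\delta.
\end{equation}
We call \eqref{fast} with $\delta=0$ the \emph{frozen system}. Its energy is
\[
\cH=\tfrac12\dot h^2+\dot W^2+h(W^2-B)+2MW .
\]
For every $\delta\ge0$, direct computation gives
\begin{gather}
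\frac d{d\tau}\bigl(\cH+4YM-4\delta\dot W\bigr)=0,\label{energy}\\
\frac{d^2}{d\tau^2}\bigl(h^2-\tfrac12W^2\bigr)=\tfrac52\dot h^2+Bh+3MW-\cH.\label{virial}
\end{gather}

\subsection{Technical lemmas}
\begin{lemma}\label{sturm}
Let $\omega>0$. If $P>0$ and $\ddot P+\omega^2P\ge0$ on $(0,\ell)$, and $P(0)=P(\ell)=0$, then $\ell\ge\pi/\omega$.
\end{lemma}
\begin{proof}Multiply by $\sin(\pi\tau/\ell)$ and integrate by parts.\end{proof}

For $0\le\mu\le1$ let $S_\mu(t)=e^{-tJ(\p_x^3+\mu\p_x)}$, a unitary group on $H^k$. On a time interval $I\subset[0,1]$ put
\[
\|u\|_{X^k}=\|u\|_{L^\infty_IH^k}+\|\p_x^{k+1}u\|_{L^\infty_xL^2_I}+\|u\|_{L^2_xL^\infty_I}.
\]
\begin{lemma}\label{linear}
Let $k\ge2$. Uniformly in $\mu$ and $I$,
\begin{gather}
\|S_\mu(t)f\|_{X^k}\lesssim\|f\|_{H^k},\qquad
\|\p_x(uw)\|_{L^1_IH^k}\lesssim|I|^{1/2}\|u\|_{X^k}\|w\|_{X^k},\label{lin1}\\
\Bigl\|\p_x\int_IS_\mu(-t)F(t)\,dt\Bigr\|_{L^2}\lesssim\|F\|_{L^1_xL^2_I}.\label{lin2}
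\end{gather}
\end{lemma}
\begin{proof}
After diagonalizing $J$, the group $S_\mu$ consists of two Airy groups composed with translations by $\pm\mu t$. The smoothing estimate $\|\p_xS_\mu(t)f\|_{L^\infty_xL^2_I}\lesssim\|f\|_{L^2}$ follows from Sobolev's inequality for frequencies $|\xi|\le1$. For $|\xi|\ge1$ it follows from Plancherel's theorem in $t$, because $3\xi^2-\mu\ge2\xi^2$. Its dual is \eqref{lin2}.

By \cite{KPV1}, $\|\sup_{|t|\le1}|e^{t\p_x^3}f|\|_{L^2}\lesssim\|f\|_{H^s}$ for $s>3/4$. The translations cost at most one more derivative, since $\sup_{|z-x|\le1}|g(z)|\le\int_{x-1}^{x+1}(|g|+|g'|)$. This gives the first estimate in \eqref{lin1}. For the second, use $\|u\,\p_x^{k+1}w\|_{L^2_{t,x}}\le\|u\|_{L^2_xL^\infty_I}\|\p_x^{k+1}w\|_{L^\infty_xL^2_I}$ for the two extreme terms of the Leibniz formula, and Sobolev's inequality for the others.
\end{proof}

\section{Analysis of the frozen system}
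\subsection{A barrier}
For $\kappa>0$ define
\begin{equation}\label{Psi}
\Psi=(h+2\kappa)^2-(W-M/\kappa)^2-9\kappa^2 .
\end{equation}

\begin{lemma}\label{barrier}
Let $r=1.22$. Consider a solution of the frozen system and a constant $\kappa>0$ with
\[
0\le B\le r^2\kappa^2,\qquad0\le M\le r\kappa^2,\qquad0<\cH-2\kappa B\le\kappa^3/10.
\]
At any time when $h>0$ and $\Psi=\dot\Psi=0$, we have $\ddot\Psi<0$.
\end{lemma}

\begin{proof}
The scaling $(h,W,M,B,\tau)\mapsto(h/\kappa,W/\kappa,M/\kappa^2,B/\kappa^2,\sqrt\kappa\tau)$ reduces the proof to $\kappa=1$. Put $x=M-W$, $\eta=h+2=\sqrt{9+x^2}$ and $\sigma=\cH-2B$. The kinetic energy is
\[
K=\tfrac12\dot h^2+\dot W^2=\sigma+\eta(B-W^2)-2xW .
\]
The condition $\dot\Psi=0$ reads $\eta\dot h=-x\dot W$, and gives $\dot h^2-\dot W^2=-6K/(6+x^2)$. We insert this in
\[
\tfrac12\ddot\Psi=\dot h^2-\dot W^2+\eta(B-W^2)-x^2-(\eta-1)xW
\]
and use $(\eta-1)(\eta^2-3)-12=(\eta-3)(\eta^2+2\eta+3)$. The result is
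\[
\tfrac12(6+x^2)\ddot\Psi=-6\sigma-x^2\eta G,\qquad
G=W^2+(1-q)xW+\eta-\frac3\eta-B,\qquad q=\frac{\eta-3}{\eta(\eta+3)}\in[0,1).
\]
It remains to prove $G\ge0$.

If $x\le0$, then $W\ge|x|$ and $G\ge2-r^2>0$. If $0\le x\le2r$, then $G\ge\eta-3/\eta-x^2/4-r^2$. This function decreases in $x$, and it exceeds $0.11$ at $x=2r$.

Let $x\ge2r$, so that $-W\ge x-r\ge x/2$. On this range $G$ increases and $K$ decreases as functions of $-W$. Hence $K\ge0$ implies
\[
x\bigl(\eta(x-2r)-2(x-r)\bigr)\le1/10 .
\]
The bracket increases in $x$, and the left side exceeds $0.19$ at $x=3.42$. So $x<3.42$. Also
\[
G/x\ge G_1(x)+G_2(x)-r,\qquad G_1=\frac{x^2+6}{x\eta},\quad G_2=q\,(x-r).
\]
On $[2.44,3.42]$ the function $G_1$ decreases and $G_2$ increases. Their values at the endpoints give the following lower bounds:
\[
\begin{array}{c|ccc}
x&[2.44,\,2.9]&[2.9,\,3.2]&[3.2,\,3.42]\\\hline
G_1&1.190&1.156&1.137\\
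G_2&0.039&0.065&0.084
\end{array}
\]
In each column the sum exceeds $r$. The lemma is proved.
\end{proof}

\subsection{Main proposition for the frozen system}
Let $m_-=0.82$, and take $B=1$, $M=m\in[m_-,1]$. The point $(h,W)=(-m,1)$ is an equilibrium of energy $\cH=2m$. Its eigenvalues are $\pm\sqrt{2/\rho}$ and $\pm i\sqrt\rho$, where $\rho\ge1$ solves $\rho^2+m\rho=2$. Let $\gamma_m$ be the branch of its unstable manifold on which $W<1$ near $\tau=-\infty$. Let
\[
\Psi_m=(h+2m)^2-(W-1)^2-9m^2
\]
be the function \eqref{Psi} along $\gamma_m$, with $\kappa=m$.

\begin{proposition}\label{orbit}
\begin{enumerate}
\item Along $\gamma_m$, the function $W$ has a first zero, which we place at $\tau=0$, and a second zero $\tau_m$. Both are simple, $\tau_m$ is continuous in $m$, and $h(\tau_m)\ge0$.
\item For $m=m_-$ the orbit is global and $h\to\infty$ as $\tau\to\infty$. Moreover $h\ge3m$ and $|W-1|\le8/3$ for $\tau\ge\tau_m$.
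\item There is $m_+\in(m_-,1)$ such that $\Psi_m(\tau_m)>0$ for $m_-\le m<m_+$, while $\Psi_m(\tau_m)=0$ and $\dot\Psi_m(\tau_m)<0$ for $m=m_+$.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{orbit}}
We use the notation
\[
f=1-m\in[0,0.18],\qquad p=1-W,\qquad P=-W,\qquad d=h+W.
\]
For $m=1$ the line $d=0$ is invariant, and $\gamma_1$ is a $\mathrm{sech}^2$ solitary wave of the kind found in \cite{Ch}. Thus $d$ measures the distance to this wave.

\medskip
{\bf Step 1. The first zero of $W$.} Put $e=h+m-\rho p$ and $c=\rho^2-1$. Then
\[
\ddot p=mp+(1-p)(\rho p+e),\qquad\ddot e=cp^2-\rho(1-p)e .
\]
From $(\rho-1)(\rho+1+m)=f$ and $\rho+m=2/\rho$ we get
\[
\rho<1.0625,\qquad f/3\le\rho-1\le0.35f,\qquad2f/3\le c\le0.73f.
\]
As $\tau\to-\infty$ we have $e=cp^2/(\rho+8/\rho)+O(p^3)$, and $e\equiv0$ if $m=1$. So $0\le e\le cp^2/4$ initially. As long as this holds and $p\le1$,
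\[
(m+1)p-p^2\le\ddot p\le2p,\qquad0.734\,cp^2\le\ddot e\le cp^2.
\]
The first pair of inequalities gives $1.07p\le\dot p\le\sqrt2p$. Integrating the second pair then gives
\[
0.259\,cp^2\le\dot e\le0.47\,cp^2,\qquad0.09\,cp^2\le e\le0.22\,cp^2 .
\]
By continuity these bounds persist until $p=1$. This happens at a finite time, which we call $0$. At that time $\dot p^2=m+\rho/3+2\int_0^1(1-p)e\,dp$. Since $d=f+(\rho-1)p+e$, we obtain
\begin{equation}\label{data}
1.173\le\dot P(0)^2\le\tfrac43,\qquad d(0)\ge1.39f,\qquad0.53f\le\dot d(0)\le0.75f.
\end{equation}
For $m=m_-$ we have $1.0624<\rho<1.0625$, and the same bounds give
\begin{equation}\label{data-}
\dot P(0)^2\le1.18,\qquad0.25\le h(0)=d(0)\le0.275,\qquad\dot h(0)\ge1.18 .
\end{equation}

{\bf Step 2. The second zero of $W$.} We have
\begin{equation}\label{Pd}
\ddot P=m-hP=m-P^2-dP,\qquad\ddot d=f+Pd,\qquad\ddot h=1-P^2.
\end{equation}
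While $P\ge0$, both $d$ and $\dot d$ are nonnegative and nondecreasing. Therefore
\begin{equation}\label{EP}
\dot P^2-2mP+\tfrac23P^3+dP^2\quad\text{is nondecreasing,}
\end{equation}
its derivative being $\dot dP^2$. During the initial rise of $P$,
\begin{equation}\label{rise}
\dot P^2\le\dot P(0)^2+2mP-d(0)P^2-\tfrac23P^3,
\end{equation}
and so $P\le2$. By \eqref{EP}, we have $\ddot P\le-m$ whenever $P>0$ and $|\dot P|\le\dot P(0)$. Hence $\dot P$ crosses the interval $[-\dot P(0),\dot P(0)]$ downwards in finite time and does not return. So $P$ has a single maximum, at most $2$, and then a simple zero $\tau_m$. There $h=d\ge0$. This proves (1).

\medskip
{\bf Step 3. Escape for $m=m_-$.} By \eqref{data-} and \eqref{rise}, $P\le1.7$ and $\dot P\le\sqrt2$ on $[0,\tau_m]$. Also $P\le1.09\tau+0.41\tau^2$, since $\ddot P\le m$. We use this last bound for $\tau\le0.4$ and the first two afterwards. This gives
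\[
P(\tau)\le1.365\min(\tau,1.25)\quad\text{on }[0,\tau_m].
\]
On the same interval it follows that
\begin{equation}\label{hlow}
h(\tau)\ge0.25+1.18\tau+\frac{\tau^2}2-1.864\int_0^\tau(\tau-s)\min(s,1.25)^2ds .
\end{equation}
At $\tau=1.7$ the right side exceeds $2.48$, while $3m=2.46$. If $h\le3m$ on $[0,\tau_m]$, then $\tau_m>2$ by Lemma \ref{sturm}, which contradicts \eqref{hlow}. So $h$ first reaches $3m$ at a time $\tau'<\min(\tau_m,1.7)$.

Let $\Theta=h^2-p^2/2$. By \eqref{virial} and the conservation of energy,
\begin{equation}\label{Theta}
\ddot\Theta=\tfrac52\dot h^2+(h-3m)p,\qquad\tfrac12\dot h^2+\dot p^2=p\bigl(2m+h(2-p)\bigr).
\end{equation}
We have $\dot\Theta(0)\ge-0.5$ by \eqref{data-}. The Cauchy-Schwarz inequality gives
\[
\frac52\int_0^{\tau'}\dot h^2d\tau\ge\frac52\cdot\frac{(2.46-0.275)^2}{1.7}>7.02 .
\]
By \eqref{hlow},
\[
\int_0^{\tau'}(3m-h)p\,d\tau\le\int_0^{1.7}\bigl(2.21-1.18\tau-0.5\tau^2+0.156\tau^4\bigr)(1+1.365\tau)\,d\tau<2.83,
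\]
where the last integrand is positive. Hence $\dot\Theta(\tau')>3.69>4\sqrt m$.

When $h\ge3m$, \eqref{Theta} gives $0\le p\le8/3$ and $\ddot\Theta\ge0$. When $h=3m$, it also gives $p^2\dot p^2\le mp^3(8-3p)\le16m$. Since $\dot\Theta=2h\dot h-p\dot p$, we conclude that $\dot h>0$ whenever $h=3m$ and $\dot\Theta>4\sqrt m$. So the inequalities $h\ge3m$ and $\dot\Theta>4\sqrt m$ persist after $\tau'$. The orbit is global because $W$ is bounded, and $\Theta\to\infty$. This proves (2).

\medskip
{\bf Step 4. The value $m_+$.} By (2), $\Psi_m(\tau_m)\ge16m^2-64/9>0$ for $m=m_-$. For $m=1$ we have $h(\tau_m)=0$ and $\Psi_m(\tau_m)<0$. Let $m=m_+$ be the smallest zero of $m\mapsto\Psi_m(\tau_m)$. We assume that $\dot\Psi_m(\tau_m)\ge0$ and derive a contradiction.

Put $\eta=\sqrt{9m^2+1}$ and $a=-\dot P(\tau_m)>0$. At the time $\tau_m$,
\[
d=h=\eta-2m,\qquad\tfrac12\dot h^2+a^2=\eta,\qquad\dot h\ge-a/\eta,\qquad\dot d=\dot h+a.
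\]
On this arc of an ellipse, $\dot h+a$ is smallest when $\dot h=-a/\eta$. Thus
\begin{equation}\label{end}
d(\tau_m)\le1.163-0.81f,\qquad\dot d(\tau_m)\ge\frac{\eta-1}{\sqrt{\eta+1/(2\eta)}}\ge1.186-1.15f .
\end{equation}
It suffices to check the two linear bounds at $f=0$ and $f=0.18$. Indeed $\eta$ is convex in $f$, and the quotient is increasing and concave in $\eta$, so in the quotient we may replace $\eta$ by its lower bound $(10-9f)/\sqrt{10}$.

On $[0,\tau_m]$ we have $h\le3.17$, so $\tau_m>1$ by Lemma \ref{sturm}. By \eqref{EP}, $\dot P^2\le\sqrt{10}+4/3<(17/8)^2$ on this interval, and hence $P(\tau_m-s)\le17s/8$. For $0\le s\le1$, the function $s\mapsto d(\tau_m-s)$ and its derivative are therefore bounded above by $\bar d$ and $\bar d'$, where
\[
\bar d''=f+\tfrac{17}8s\,\bar d,\qquad\bar d(0)=1.163-0.81f,\qquad\bar d'(0)=-1.186+1.15f.
\]
Summing the power series gives, with coefficients rounded to four decimals,
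\[
\bar d(1)=1.3800\,\bar d(0)+1.1863\,\bar d'(0)+0.5552f,\qquad
\bar d'(1)=1.2198\,\bar d(0)+1.7732\,\bar d'(0)+1.2822f .
\]
Consequently
\begin{equation}\label{back}
d(\tau_m-1)\le0.2+0.8f,\qquad\dot d(\tau_m-1)\ge0.68-2.34f .
\end{equation}

On $[0,\tau_m-1]$ we now have $h=d+P\le2.344$. On $[\tau_m-1,\tau_m]$ we have $h\le1.163+0.62+0.5<2.344$, because $\ddot h\le1$ and $-\dot h(\tau_m)\le\eta^{-1/2}<0.62$. Lemma \ref{sturm} gives $\tau_m\ge2.05$. By \eqref{data} and $\ddot d\ge f$, we get $d(\tau_m-1)\ge2.49f$. With \eqref{back}, this yields
\[
f\le0.118,\qquad\dot d(\tau_m-1)>0.4 .
\]
On the other hand, multiply $\ddot d\le f+2d$ by $\dot d$ and integrate from $0$. By \eqref{data} and \eqref{back}, at the time $\tau_m-1$,
\[
\dot d^2\le2d^2+2fd-6f^2\le0.08+1.04f-3.12f^2<0.16 .
\]
This contradiction proves (3). \qed

\section{The proof of Theorem \ref{thm1}}
\subsection{Solutions that decay at infinity}

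\begin{proposition}\label{outer}
For small $\delta>0$ and $(m,Y_0)\in[m_-,1]\times[0,2]$, system \eqref{slow} has a solution on $[Y_0,\infty)$ with $h,\,W-Y\in S^{-2}$. Its data $(h,W,\dot h,\dot W,M,B)$ at $Y_0$ are continuous in $(\delta,m,Y_0)$. As $\delta\to0$ they converge, uniformly in $(m,Y_0)$, to those of $\gamma_m$ at the time $\tau_m$.
\end{proposition}

\begin{proof}
We first work on $[Y_1,\infty)$, with $Y_1\in[0,3]$. All bounds are uniform in $(m,Y_1)$.

\medskip
{\bf Step 1. Approximate solutions.} Let $W_0W_0'=2Y-W_0$ with $W_0(Y_1)=1$. Since $W_0'\ge-1$, and $W_0'>0$ when $W_0<2Y$, we have $W_0\ge2/3$. The quantity $(W_0-Y)(W_0+2Y)^2$ is constant, so $W_0-Y\in S^{-2}$. The functions
\[
W_0,\qquad B_0=W_0^2,\qquad M_0=\frac{m(1+2Y_1)}{W_0+2Y},\qquad h_0=-\frac{M_0}{W_0}\in S^{-2}
\]
solve \eqref{slow} with $\delta=0$. We continue with a formal series in $\delta^2$. For $j\ge1$ its coefficients must satisfy $B_j'=-2W_j$, $M_j'=h_j$ and
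\[
2W_0W_j=B_j-h_{j-1}''-\sum_{0<i<j}W_iW_{j-i},\qquad W_0h_j=-M_j-W_{j-1}''-\sum_{0\le i<j}h_iW_{j-i}.
\]
By induction, first $B_j$ and then $M_j$ solve an equation $g'+g/W_0=F$ with $F\in S^{-2-3j}$. An integrating factor is $W_0+2Y$. Integrating from infinity gives $B_j,M_j\in S^{-1-3j}$ and $h_j,W_j\in S^{-2-3j}$. The sum over $j<n$ solves \eqref{slow} up to errors in $\delta^{2n}S^{-1-3n}$.

\medskip
{\bf Step 2. An exact solution.} Put $\alpha=\delta(1+Y)^{-3/2}$ and $s=\delta^{-1}\int_{Y_1}^Y\sqrt{W_0}$. Then $-\p_s\alpha\sim\alpha^2$. We add to the truncated series for $(h,W,M,B)$ the correction $(W_0z_1,W_0z_2,W_0^2z_3,W_0^2z_4)$, and set $z=(z_1,\dots,z_4,\p_sz_1,\p_sz_2)$. The equations become
\[
\p_s^2z_1=z_4-2z_2-z_2^2,\qquad\p_s^2z_2=-z_3-z_1+\frac{M_0}{W_0^2}z_2-z_1z_2,\qquad\p_sz_3=\p_sz_4=0,
\]
up to a source bounded by $C_n\alpha^{2n}$ and linear terms with coefficients bounded by $C\alpha$. Here $C$ does not depend on $n$, provided $\alpha$ is small in terms of $n$.

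The displayed linear part has a semisimple double eigenvalue $0$, a pair of nonzero imaginary eigenvalues, and two real eigenvalues $\pm\omega(s)$ with $\omega\ge2^{1/4}$. Its coefficient $M_0/W_0^2$ is nonnegative and bounded, with $s$-derivative $O(\alpha)$. So we can put it in real block diagonal form at the cost of further linear terms of size $O(\alpha)$.

We integrate the component associated with $-\omega$ forward from the value $0$ at $s=0$, and the other five backward from $s=\infty$. For small $\delta$,
\[
\int_s^\infty\alpha^{n+1}ds'\le\frac Cn\alpha(s)^n,\qquad\int_0^se^{-(s-s')}\alpha(s')^{n+1}ds'\le C\alpha(s)^{n+1}.
\]
Fix $n$ large and then take $\delta$ small. The integral equation is a contraction on $\{|z|\le\alpha^n\}$, and we obtain an exact solution $z$.

\medskip
{\bf Step 3. The exponential mode.} The difference $\tilde z$ between another solution and $z$ solves a system of the same form without source. We give its $-\omega$ component a fixed small value $\varsigma\neq0$ at $s=0$. Since $\omega>1$, the same integral equation is a contraction on $\{|\tilde z|\le2|\varsigma|e^{-s}\}$ for small $\delta$.

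By Ascoli's theorem and uniqueness, both fixed points depend continuously on $(\delta,m,Y_1)$, locally uniformly in $s$ and up to $\delta=0$. For $\delta=0$ we get a nonconstant solution of the frozen system with $B=1$, $M=m$, which tends to the equilibrium as $s\to\infty$. For the right sign of $\varsigma$ it is $\gamma_m(\tau_m-\ell(m)-s)$, with $\ell(m)>0$ continuous. We take $Y_1=Y_0+\delta\ell(m)$ and continue the solution to $Y_0$ by \eqref{fast}. This gives the assertions on the data.

\medskip
{\bf Step 4. Symbol estimates.} Fix $\delta$ and let $n'>n$. On a neighborhood of infinity, where $\alpha$ is small enough, Step 2 gives a solution which differs from the series truncated at order $n'$ by $O(\alpha^{n'})$ in the variables $z$. Its difference with our solution is $O(\alpha^n)$. This difference solves a linear system with the same principal part and a perturbation of size $O(\alpha)$. The corresponding integral equation is a contraction for both weights $\alpha^n$ and $e^{-s}$, so the difference decays exponentially.

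Thus the formal series is an asymptotic expansion of our solution to all orders as $Y\to\infty$. By \eqref{slow}, each derivative of the remainder costs only a fixed power of $Y$. Hence $h,\,W-Y\in S^{-2}$.
\end{proof}

\subsection{The exit time and the a priori estimates}
From now on $(m,Y_0)$ belongs to the rectangle $\Omega=[m_-,m_+]\times[0,2]$. We continue the solution of Proposition \ref{outer} by \eqref{fast}, with $\tau=0$ at $Y=Y_0$. The symbol $o(1)$ refers to $\delta\to0$, uniformly on $\Omega$. We use the function $\Psi$ of \eqref{Psi} with the slowly varying value
\begin{equation}\label{kappa}
\kappa=(1-\theta)\frac{mE}B,\qquad E=1+2Y_0-\frac{2YM}m .
\end{equation}
By \eqref{energy}, $\cH=2mE+4\delta\dot W+o(1)$.

By Propositions \ref{orbit} and \ref{outer}, we can fix $0<\theta\le10^{-4}$ so that the following holds for small $\delta$.
\begin{enumerate}
\item[(a)] If $\Psi(0)\le0$, then $\dot\Psi(0)<0$.
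\item[(b)] If $m=m_+$, then $\dot\Psi<0$ on an interval $[0,\tau'']$, and $\Psi(\tau'')<0$.
\item[(c)] If $m=m_-$, then $\Psi\ge1$ for all $\tau\ge0$ along the limiting orbit $\gamma_m(\tau_m+\tau)$.
\end{enumerate}
Let $R$ be a large constant, which will be fixed before $\delta$. The \emph{exit time} $\tau_*\le2/\delta$ is the first $\tau\ge0$ at which one of the inequalities
\begin{equation}\label{block}
\Psi>0,\qquad h<R,\qquad M>0,\qquad Y>0
\end{equation}
fails.

\begin{proposition}\label{apriori}
For small $\delta$, the solution exists up to $\tau_*$. On $[0,\tau_*]$ it satisfies
\begin{gather}
C^{-1}\le B\le C,\qquad|W|+\kappa\le C,\qquad\dot h^2+\dot W^2\le CR,\qquad\cH=2mE+o(1),\label{rough}\\
E\ge1-o(1),\qquad M\le m+o(1),\qquad B^{3/2}\le E+o(1),\qquad h\ge0.8,\label{fine}
\end{gather}
with $C$ independent of $R$.
\end{proposition}

\begin{proof}
The bounds hold at $\tau=0$, so we may assume $\tau_*>0$.

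\medskip
{\bf Step 1. Rough bounds.} Consider the maximal interval on which the solution exists and satisfies \eqref{block}, $h>0$, $B>0$ and $|\cH-2mE|<1$. There $M$ decreases, so $M\le m+o(1)$ and $1-o(1)\le E\le5$. The inequality $\Psi>0$ gives $h>\kappa\ge0.8/B$. From $h(W^2-B)+2MW\le\cH\le11$ we deduce $|W|\le C(1+B)$. Hence
\[
|\dot B|/B\le C\delta(1+h)=C(\delta-\dot M).
\]
Integrating gives $|\log B|\le C$, and \eqref{rough} follows. In particular the interval can only end at $\tau_*$.

\medskip
{\bf Step 2. Averaged inequalities.} Put $t=\delta\tau=Y_0-Y$ and $\nu=1-M/m$, so that $E=1+2t+2Y\nu$. We claim that
\begin{equation}\label{claim}
B\le(1+2t)^{2/3}+o(1).
\end{equation}
Together with $h\ge\kappa$, this gives the rest of \eqref{fine}.

Take any sequence of parameters with $\delta\to0$. After extraction, the parameters and $\delta\tau_*$ converge, $B$ and $\nu$ converge uniformly to Lipschitz functions of $t$, and $W$ converges weakly to a function $\overline W$. We keep the notation $B,\nu,E$ for the limits, so $B(0)=1$ and $\nu(0)=0$. The $\tau$-derivative of a bounded quantity tends to zero in the sense of distributions in $t$. By the equation for $h$, the weak limit of $W^2$ is therefore $B$. Using also \eqref{virial} and $h\ge\kappa$, we get almost everywhere
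\begin{equation}\label{av}
B'=2\overline W-4Y,\qquad\overline W\le\sqrt B,\qquad3(1-\nu)\overline W+B\nu'\le2E,\qquad B\nu'\ge(1-\theta)E .
\end{equation}
Here the prime is $d/dt$. In particular $B'<1$ near $t=0$, so $B<(1+2t)^{2/3}$ for small $t>0$.

\medskip
{\bf Step 3. Proof of \eqref{claim}.} Suppose that $B=(1+2t)^{2/3}$ at a first time $t_2\in(0,Y_0]$. On $[0,t_2]$ we have $\overline W\le1+\frac23t$ and $\nu'\ge1-\theta$. The function
\[
D(t)=2\int_0^t\bigl(1+\tfrac23s-\overline W(s)\bigr)ds
\]
is then nonnegative and nondecreasing, and
\[
B(t)=1+(2-4Y_0)t+\tfrac83t^2-D(t).
\]
Since $(1+2t)^{2/3}\ge1+\frac43t-\frac49t^2$ and $t_2\le Y_0$, we find $D(t_2)\le t_2(\frac23-\frac89Y_0)$. In particular $Y_0\le3/4$. Let $\Lambda=3+4Y_0$. We have $\Lambda Y_0(\frac23-\frac89Y_0)=2Y_0(1-\frac{16}9Y_0^2)\le1/\sqrt3$. Therefore
\begin{equation}\label{Dup}
D(t_2)\le\min\Bigl(\frac{2t_2}3,\ \frac1{\sqrt3\Lambda}\Bigr).
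\end{equation}

Let $t_1=\min(t_2,\frac7{8\Lambda})$. Since $t_1\le Y_0$, we have $t_1\le1/4$. For $t\le t_1$, minimizing over $Y_0$ gives
\[
B(t)\ge1+(2-4Y_0)t+\tfrac83t^2-\tfrac23Y_0+\tfrac89Y_0^2\ge\tfrac78+\tfrac12t-\tfrac{11}6t^2\ge\tfrac78 .
\]
We add $3\nu\overline W\le(3+2t)\nu$ to the third relation in \eqref{av}. This gives
\[
3\overline W\le2+4t+\Lambda\nu-\tfrac78\nu'\quad\text{on }[0,t_1].
\]
Moreover
\[
\int_0^{t_1}\bigl(\tfrac78\nu'-\Lambda\nu\bigr)dt=\int_0^{t_1}\nu'(t)\bigl(\tfrac78-\Lambda(t_1-t)\bigr)dt\ge(1-\theta)\tfrac7{16}t_1 .
\]
Hence $\frac32D(t_1)\ge t_1-t_1^2+0.43\,t_1\ge\frac98t_1$, that is,
\[
D(t_1)\ge\min\Bigl(\frac{3t_2}4,\ \frac{21}{32\Lambda}\Bigr).
\]
This contradicts \eqref{Dup}. The proposition is proved.
\end{proof}

\begin{lemma}\label{exit}
For $R$ large and $\delta$ small, the following holds. If $\Psi(\tau_*)\le0$, then $\dot\Psi(\tau_*)<0$. If $h(\tau_*)=R$, then $\dot h(\tau_*)>0$ and $\dot\Psi(\tau_*)>0$. The time $\tau_*$ is continuous in $(\delta,m,Y_0)$.
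\end{lemma}

\begin{proof}
Let $\Gamma=h^2-W^2/2$. By \eqref{virial} and \eqref{rough}, there is $R_0>\Gamma(0)$, independent of $R$, such that $\ddot\Gamma\ge1$ when $\Gamma\ge R_0$. Suppose that $h(\tau_*)=R$. Integrating from the last time at which $\Gamma=R_0$, we get $\dot\Gamma\ge\sqrt{2(\Gamma-R_0)}\ge R$ at $\tau_*$. By \eqref{rough}, both $2h\dot h$ and $\dot\Psi$ differ from $\dot\Gamma$ by $O(\sqrt R)+o(1)$. So they are positive if $R$ is large. We fix such an $R$.

Suppose that $\Psi(\tau_*)\le0$. If $\tau_*=0$ we use (a). Otherwise $\Psi(\tau_*)=0$ and $\Psi>0$ before $\tau_*$. So either $\dot\Psi(\tau_*)<0$, or $\dot\Psi(\tau_*)=0\le\ddot\Psi(\tau_*)$. Assume that the second case occurs along a sequence $\delta\to0$. The first two derivatives of $M$ and $\kappa$ are $O(\delta)$. In the limit we obtain a state of the frozen system with $h>0$ and $\Psi=\dot\Psi=0\le\ddot\Psi$. By Proposition \ref{apriori} it satisfies
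\[
\frac{\sqrt B}\kappa\le\frac1{(1-\theta)m}<1.22,\qquad
0\le\frac M{\kappa^2}\le\frac1{(1-\theta)^2m}<1.22,\qquad
\frac{\cH-2\kappa B}{\kappa^3}=\frac{2\theta}{1-\theta}\frac B{\kappa^2}\in\Bigl(0,\frac1{10}\Bigr].
\]
This contradicts Lemma \ref{barrier}.

Finally $\dot M<0$ and $\dot Y<0$. Every exit from \eqref{block} is thus transversal, and $\tau_*$ is continuous.
\end{proof}

\subsection{The degree argument}
Define the continuous map
\[
F_\delta=(F_1,F_2):\Omega\to\R^2,\qquad F_1=\dot\Psi(\tau_*),\quad F_2=(M-Y)(\tau_*).
\]
We examine the four sides of $\Omega$ in turn.
\begin{itemize}
\item If $Y_0=0$, then $\tau_*=0$ and $F_2>0$.
\item If $m=m_+$, then $F_1<0$ by (b).
\item If $Y_0=2$, then $F_2\le1-2+0.4+o(1)<0$, because $\dot M-\dot Y=\delta(1-h)\le0.2\,\delta$.
\item If $m=m_-$, the limiting orbit reaches $h=R+1$ in finite time, with $\Psi\ge1$ by (c). So $\tau_*$ is bounded independently of $\delta$, $M(\tau_*)=m+o(1)$, and the exit is through $h=R$ or $Y=0$. Thus $F_1>0$ or $F_2>0$.
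\end{itemize}
Along these sides a continuous argument of $F_\delta$ lies successively in $(0,\pi)$, $(\frac\pi2,\frac{3\pi}2)$, $(\pi,2\pi)$ and $(\frac{3\pi}2,3\pi)$. Hence $F_\delta$ has degree one with respect to $0$.

We now use the continuation theorem of Leray and Schauder \cite{LS}: if a continuous family of maps has no zero on the boundary and nonzero degree, then its zero set contains a compact connected set joining the two ends of the parameter interval. For small $\delta_0$ and any $0<\delta_1<\delta_0$, we get a connected set $\mathcal C$ of zeros $(\delta,m,Y_0)$ which meets both $\delta=\delta_0$ and $\delta=\delta_1$. At a zero, Lemma \ref{exit} excludes an exit through $\Psi\le0$ or $h=R$. Therefore
\begin{equation}\label{zero}
M=Y=\dot\Psi=0\ \text{ at }\tau_*,\qquad\tau_*\ge\frac{M(0)}{\delta R}\ge\frac{0.8}{\delta R}.
\end{equation}

\subsection{End of the proof}
It remains to achieve $W(\tau_*)=0$. Let
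\[
\mathcal E=\dot W^2+hW^2+2MW=\cH+Bh-\tfrac12\dot h^2 .
\]
We claim that $\mathcal E>0$ on $[0,\tau_*]$, for small $\delta$ and every zero of $F_\delta$.

Suppose not. We translate time and let $\delta\to0$ along a sequence. This gives a solution of the frozen system on a closed interval containing $0$, with $h\ge0.8$, $B>0$, $\cH>0$ and $\mathcal E(0)\le0$. In particular $\dot h(0)\ne0$. For the frozen system $\dot{\mathcal E}=W^2\dot h$. Follow the solution in the direction of time in which $h$ decreases. Then the inequalities $\mathcal E\le0$ and $\dot h^2\ge2\cH$ persist. Since $h\ge0.8$, we reach an endpoint of the interval in finite time. At the initial endpoint $W=0$ and $\dot W\ne0$, which contradicts $\mathcal E\le0$. At the final endpoint $M=0$, so $\mathcal E\le0$ forces $W=\dot W=0$. Then $\dot\Psi=0$ gives $\dot h=0$, again a contradiction. This proves the claim.

In particular $(W,\dot W)$ does not vanish. We write $(W,\dot W)=\varrho(\sin\phi,\cos\phi)$, with $\varrho>0$ and $\phi(0)$ close to $0$. The angle $\phi(\tau_*)$ is continuous on the set of zeros, and
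\[
\varrho^2\dot\phi=\dot W^2+hW^2+MW=\tfrac12\mathcal E+\tfrac12(\dot W^2+hW^2)\ge0.4\,\varrho^2 .
\]
By \eqref{zero}, $\phi(\tau_*)\ge0.32/(\delta R)$. On the other hand, $\phi(\tau_*)$ is bounded on the compact set of zeros with $\delta=\delta_0$. If $\delta_1$ is small enough, then $\phi(\tau_*)\in\pi\mathbb Z$ at some point of $\mathcal C$.

At this point $W=M=Y=0$ at the time $\tau_*$. It follows that $\dot B=\dot E=\dot\kappa=0$ at that time, and $\dot\Psi=0$ reduces to $\dot h=0$. So \eqref{goal} holds, and \eqref{Qdef} is a profile with the required parity and decay. It satisfies $Q_1(0)\ge0.8\,(2\delta_0^2)^{-1/3}$. Since $\delta_0$ is arbitrarily small, there are infinitely many profiles. Theorem \ref{thm1} is proved. \qed

\section{The proof of Theorem \ref{thm2}}
For $0\le\mu\le1$ we consider
\begin{equation}\label{mu}
\p_tU+J(\p_x^3+\mu\p_x)U+\p_xN(U)=0 .
\end{equation}
If $U$ solves \eqref{Bsq}, then $\lambda^2U(\lambda^3t,\lambda x)$ solves \eqref{mu} with $\mu=\lambda^2$. For $\mu=0$ we have the solution
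\[
U_*(t,x)=(1-3t)^{-2/3}Q\bigl((1-3t)^{-1/3}x\bigr).
\]
Its scale is halved at the time $\bar t=7/24$. So $\mathcal DU_*(\bar t)=Q$, where $\mathcal Dg=\frac14g(\cdot/2)$. The norm of $\mathcal D$ on $H^k$ is at most $2^{-3/2}$. In this section $\|\cdot\|$ is the norm of $H^k$, and $X^k$ refers to $I=[0,\bar t]$.

\subsection{The flow near the self-similar solution}
\begin{proposition}\label{step}
For small $\mu$ and $\|\xi\|$, the solution of \eqref{mu} with datum $Q+\xi$ exists on $[0,\bar t]$, with $\|U-U_*\|_{X^k}\lesssim\mu+\|\xi\|$. Moreover
\[
U(\bar t)=U_*(\bar t)+S_\mu(\bar t)\xi+K_\mu\xi+r_\mu(\xi),
\]
where $K_\mu$ is linear, $K_0$ is compact, $K_\mu\to K_0$ in operator norm as $\mu\to0$, and
\[
\|r_\mu(0)\|\lesssim\mu,\qquad\|r_\mu(\xi)-r_\mu(\xi')\|\lesssim(\mu+\|\xi\|+\|\xi'\|)\|\xi-\xi'\| .
\]
\end{proposition}

\begin{proof}
Let $A=N'(U_*)$, which belongs to $X^k$ by \eqref{decay}. We apply \eqref{lin1} and Duhamel's formula on finitely many short intervals. This shows that the linear problem
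\begin{equation}\label{linpb}
\p_tu+J(\p_x^3+\mu\p_x)u+\p_x(Au)=F,\qquad u(0)=\xi,
\end{equation}
has a unique solution in $X^k$. It is continuous in $H^k$, and $\|u\|_{X^k}\lesssim\|\xi\|+\|F\|_{L^1H^k}$ uniformly in $\mu$. For the solution with $F=0$ we set
\[
K_\mu\xi=-\int_0^{\bar t}S_\mu(\bar t-t)\p_x(Au)\,dt .
\]
The difference $u=U-U_*$ solves \eqref{linpb} with $F=-\p_xN(u)-\mu J\p_xU_*$. The contraction principle and \eqref{lin1} give its existence and the estimates on $r_\mu$.

For the assertions on $K_\mu$, it is enough to show that $K_{\mu_j}\xi_j\to K_0\xi$ strongly whenever $\mu_j\to0$ and $\xi_j\rightharpoonup\xi$. The corresponding solutions $u_j$ of \eqref{linpb} with $F=0$ are bounded in $L^\infty H^k\cap L^2H^{k+1}_{\rm loc}$, and $\p_tu_j$ is bounded in $L^\infty H^{k-3}$. By the Aubin-Lions lemma and uniqueness, $u_j$ converges in $L^2H^k_{\rm loc}$ to the solution $u$ with $\mu=0$ and datum $\xi$. By \eqref{lin2} and \eqref{decay},
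\[
\Bigl\|\int_0^{\bar t}S_{\mu_j}(\bar t-t)\p_x\bigl(A(u_j-u)\bigr)dt\Bigr\|\lesssim\sum_{i\le k}\bigl\|\langle x\rangle^{-1}\p_x^i(u_j-u)\bigr\|_{L^2_{t,x}}\to0 .
\]
The remaining term converges to $K_0\xi$ by dominated convergence, since $\p_x(Au)\in L^1H^k$.
\end{proof}

\subsection{Iteration over the dyadic scales}
Put
\[
\lambda_n=2^{-n}(3T)^{1/3},\qquad\mu_n=\lambda_n^2,\qquad t_n=T-\lambda_n^3/3,
\]
so that $t_0=0$ and $t_{n+1}-t_n=\lambda_n^3\bar t$. The unitary operators $G_\mu=e^{-\mu J\p_x/3}$ satisfy
\[
G_{\mu/4}\,\mathcal D\,S_\mu(\bar t)=\mathcal D\,S_0(\bar t)\,G_\mu ,
\]
because $\p_x\mathcal D=\frac12\mathcal D\p_x$ and $\frac1{24}+\frac7{24}=\frac13$. For a solution $U$ of \eqref{Bsq} we define
\[
\xi_n=G_{\mu_n}\bigl(\lambda_n^2U(t_n,\lambda_n\,\cdot)-Q\bigr).
\]
By Proposition \ref{step}, as long as $\xi_n$ is small,
\begin{equation}\label{iter}
\xi_{n+1}=\mathcal L\xi_n+g_n(\xi_n),\qquad\mathcal L=\mathcal D\bigl(S_0(\bar t)+K_0\bigr),
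\end{equation}
where
\[
g_n(\xi)=\bigl(G_{\mu_{n+1}}\mathcal DK_{\mu_n}G_{\mu_n}^{-1}-\mathcal DK_0\bigr)\xi+G_{\mu_{n+1}}\mathcal Dr_{\mu_n}(G_{\mu_n}^{-1}\xi).
\]
The operators $G_\mu$ and their adjoints tend strongly to the identity, and $K_0$ is compact. So the operator in parentheses tends to zero in norm as $\mu_n\to0$. Hence $\|g_n(0)\|\lesssim\lambda_n^2$, and the Lipschitz constant of $g_n$ on a ball centered at $0$ is arbitrarily small, uniformly in $n$, when $T$ and the radius are small.

The operator $\mathcal L$ is a compact perturbation of an operator of norm at most $2^{-3/2}$. Its spectrum in $|z|\ge2^{-\beta}$ thus consists of finitely many eigenvalues of finite multiplicity. Increasing $\beta$ slightly, we may assume that none of them has modulus $2^{-\beta}$. Let $\Pi_u$ be the spectral projection on these eigenvalues. It is real and has finite rank. Put $\Pi_s=1-\Pi_u$.

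Given $\xi^s\in\Pi_sH^k$ with $\|\xi^s\|<\lambda_0^\beta$, consider the equations
\[
\xi_n=\mathcal L^n\xi^s+\sum_{0\le j<n}\mathcal L^{n-1-j}\Pi_sg_j(\xi_j)-\sum_{j\ge n}\mathcal L^{n-1-j}\Pi_ug_j(\xi_j),\qquad n\ge0 .
\]
The negative powers of $\mathcal L$ are taken on the range of $\Pi_u$. For small $T$, the right side is a contraction on a ball $\sup_n2^{\beta n}\|\xi_n\|\le C\lambda_0^\beta$. Its fixed point solves \eqref{iter} and satisfies
\[
\|\xi_n\|\le C\lambda_n^\beta,\qquad\xi_0=\xi^s+\psi(\xi^s),
\]
where $\psi$ is Lipschitz with values in $\Pi_uH^k$.

Let $\mathcal M_T$ be the image of the graph of $\psi$ under the affine isomorphism
\[
\xi_0\mapsto\lambda_0^{-2}\bigl(Q+G_{\mu_0}^{-1}\xi_0\bigr)(\cdot/\lambda_0).
\]
For data in $\mathcal M_T$, Proposition \ref{step} applies on each interval $[t_n,t_{n+1}]$. It gives a solution on $[0,T)$ which satisfies \eqref{asym}. This proves (1).

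\subsection{Smooth compactly supported data}
The data in $C_c^\infty$ correspond to the dense affine subspace $\mathcal A=G_{\mu_0}(C_c^\infty-Q)$. Let $\xi^*$ be a point of the graph of $\psi$. Choose $\xi'\in\mathcal A$ close to $\xi^*$, and a linear map $\iota:\Pi_uH^k\to G_{\mu_0}C_c^\infty$ close to the inclusion. The point $\xi'+\iota w$ belongs to $\mathcal A$. It lies on the graph exactly when
\[
w=w-\Pi_u(\xi'+\iota w)+\psi\bigl(\Pi_s(\xi'+\iota w)\bigr).
\]
The right side has a small Lipschitz constant in $w$ and is small at $w=0$. So there is a small fixed point, and $\mathcal A$ meets the graph arbitrarily close to $\xi^*$.

Finally, for $l\ge3$ the proof of \eqref{lin1} gives $\|\p_xN(U)\|_{L^1_IH^l}\lesssim|I|^{1/2}\|U\|_{X^{l-1}}\|U\|_{X^l}$. So higher regularity persists on $[0,T)$. This completes the proof of Theorem \ref{thm2}. \qed

\section{Final comments}

1. The data of Theorem \ref{thm2} are large. For the profiles of Section 4, the total depth $1+U_1$ is also negative somewhere at the initial time. We do not know whether blow-up can occur from small data, or from data satisfying the non-cavitation condition.

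2. We have not computed the codimension of $\mathcal M_T$. It would be interesting to know whether some profile is stable modulo the symmetries.

3. The same question can be asked for solutions of finite energy of the two-dimensional system studied in \cite{LPS,SX2}.

\end{document}
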